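\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\intr}{\operatorname{int}}

\title[Recognizing the standard symplectic space]{The recognition problem for the standard symplectic space and the standard contact sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Novikov proved that no algorithm recognizes the standard smooth sphere in high dimensions. We prove the symplectic and contact counterparts. For every $n\geq 4$, no algorithm decides whether a given Weinstein structure on $\R^{2n}$ is symplectomorphic to the standard one, and no algorithm decides whether a given Weinstein fillable contact structure on $S^{2n-1}$ is standard. Subcriticality, flexibility, and the vanishing of symplectic cohomology are undecidable as well. The examples are assembled sector by sector, as in the work of Karabas and Lee on plumbings. We replace the plumbing sector by one that imposes an invertibility condition on the fundamental group of the neighboring cotangent bundle. The case $n=3$ remains open.
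\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Euclidean space carries many Weinstein structures that are not symplectomorphic to the standard one \cite{SS05,McL09,AS10b}, and their boundaries give exotic contact spheres. It is natural to ask for a procedure that tells the standard structure from all the others.

In smooth topology no such procedure exists. By a theorem of S.~P.~Novikov (see \cite{VKF74}), the sphere $S^m$ cannot be recognized by an algorithm when $m\geq5$. His proof hides an unsolvable problem in the fundamental group. For a symplectic ball there is no such place to hide it, since all the topological invariants are trivial.

This paper shows that the standard symplectic and contact structures are nevertheless unrecognizable. We first fix the input of an algorithm. A \emph{polynomial Liouville form} is a $1$-form $\lambda$ on the closed unit ball $B^{2n}$, whose coefficients are polynomials over $\mathbb{Q}$, such that $d\lambda$ is symplectic and the Liouville vector field points outward along the boundary. These conditions are open, so every Liouville form on $B^{2n}$ is homotopic to a polynomial one.

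\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Fix $n\geq4$. There exist a finitely presented group $G$ with unsolvable word problem and an algorithm that assigns to each word $w$ in the generators a polynomial Liouville form $\lambda_w$ on $B^{2n}$, with the following properties:
\begin{enumerate}[label=(\roman*)]
\item $(B^{2n},\lambda_w)$ is deformation equivalent to a Weinstein domain.
\item If $w=1$ in $G$, it is deformation equivalent to the standard ball.
\item If $w\neq1$ in $G$, its symplectic cohomology over $\mathbb{F}_2$ is nonzero.
\end{enumerate}
\end{thm}

Thus no algorithm recognizes the standard symplectic $\R^{2n}$ or the standard contact $S^{2n-1}$ for $n\geq4$. More generally, every deformation invariant property that holds for the standard ball and forces symplectic cohomology over $\mathbb{F}_2$ to vanish is undecidable. See Corollary \ref{cor:undecidable}.

Our starting point is the local-to-global description of plumbings by Karabas and Lee \cite{KL24}, which rests on sectorial descent \cite{GPS24}. They cut a plumbing into cotangent bundles and copies of one local model, the plumbing sector. Each cotangent bundle contributes the chains on a based loop space to the wrapped Fukaya category. Each local model contributes a fixed algebraic piece, which in dimension four includes the inversion of a morphism. We use this description as a method of construction: we choose the algebraic piece first and then find a sector that produces it.

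The piece that we need is the invertibility of
\begin{equation}\label{eq:map}
V\oplus V\longrightarrow V,\qquad (v_1,v_2)\longmapsto v_1(1-x_1+x_1^2)+v_2(1-x_2),
\end{equation}
where $V$ is a local system and $x_1,x_2$ are its monodromies around two loops. We glue both loops to the word $w$, in two copies of a manifold with fundamental group $G$. If $w\neq1$, then \eqref{eq:map} is bijective for some $V$ of infinite rank, and the wrapped Fukaya category is nonzero. If $w=1$, then \eqref{eq:map} is a projection, and it is bijective only for $V=0$. Vanishing of a category is not enough for (ii), however. The sector is therefore built so that, when $w=1$, the algebraic cancellation can also be carried out geometrically.

Section \ref{sec:construction} contains the construction. Sections \ref{sec:nontrivial} and \ref{sec:trivial} treat the cases $w\neq1$ and $w=1$, and Section \ref{sec:recognition} makes the construction effective.

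We close the introduction with earlier work. Seidel \cite[Section 6]{Sei08} observed that symplectic cohomology remembers a fundamental group after subcritical handles have killed it. He deduced that the isomorphism problem for simply connected Liouville domains is unsolvable in high dimensions. The closest result to ours is due to McLean \cite{McL11}. For each $n\geq8$, he constructed a sequence of Stein manifolds diffeomorphic to $\R^{2n}$ such that no algorithm decides which of them are symplectomorphic to the first one, and he proved a similar statement for contact spheres. There the comparison is with a member of the sequence. Theorem \ref{thm:intro} makes the comparison with the standard structure, which to our knowledge had not been done in any dimension, and it lowers the real dimension from $16$ to $8$.

Several ingredients come from elsewhere. The Lagrangians in Section \ref{subsec:linking} generalize disks of Abouzaid and Seidel \cite{AS10b}. Lazarev and Sylvan \cite{LS23} removed those disks in order to invert primes, and we remove a disk in order to invert \eqref{eq:map}. Isomorphisms $V\oplus V\cong V$ go back to Leavitt \cite{Lea62}, and we use Abouzaid's Floer theory with local systems of infinite rank \cite{Abo12}. The handle argument of Section \ref{sec:trivial} is related to Legendrian ambient surgery \cite{DR16} and to the subflexible domains of Murphy and Siegel \cite{MS18}.

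\section{Preliminaries}

Throughout the paper $n\geq4$, and the coefficient field is $k=\mathbb{F}_2$.

\subsection{Groups and modules}

\begin{lem}\label{lem:group}
There is a finitely presented, torsion-free, perfect group $G$ with unsolvable word problem.
\end{lem}

\begin{proof}
Boone's finitely presented group $G_0$ has unsolvable word problem. It is built from free groups by free products and HNN extensions \cite[Chapter 12]{Rot95}, so it is torsion-free. Higman's group \cite{Hig51} is finitely presented, nontrivial, perfect, and torsion-free. For each nontrivial generator of $G_0$, amalgamate a copy of Higman's group along an infinite cyclic subgroup, identifying that generator with a nontrivial element. The result is finitely presented and torsion-free, contains $G_0$, and is generated by perfect subgroups.
\end{proof}

We fix such a group $G$ and a finite presentation of it.

\begin{lem}\label{lem:module}
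Let $w\neq1$ in $G$. There is a nonzero $k$-vector space $V$ with two right $G$-actions such that \eqref{eq:map} is bijective, where $x_i$ is the operator by which $w$ acts in the $i^{\text{th}}$ action.
\end{lem}

\begin{proof}
Let $V$ be the direct sum of countably infinitely many copies of $k[G]$, with the regular action as the first action. Since $w$ has infinite order, $V$ is a free $k[w^{\pm1}]$-module of countably infinite rank. Hence $1-w+w^2$ and $1-w$ act injectively, and their images and cokernels all have countably infinite dimension. There is therefore a linear automorphism of $V$ taking $V(1-w)$ to a complement of $V(1-w+w^2)$. Transport the first action by this automorphism to define the second.
\end{proof}

\subsection{Symplectic topology}\label{subsec:symplectic}

We follow the terminology of \cite{CE12}. Two Liouville domains are \emph{deformation equivalent}, written $W\simeq W'$, if they are Liouville homotopic after a diffeomorphism. Their completions are then symplectomorphic and their boundaries are contactomorphic. By Gray stability, a cobordism attached to $W$ can be carried along to $W'$. We use two standard operations.

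\emph{Attaching a cotangent bundle.} Let $\Lambda\subset\partial W$ be a closed Legendrian, and let $C$ be a compact cobordism with incoming boundary $\Lambda$. We write $W\cup_\Lambda T^*C$ for the gluing of the corresponding Weinstein pairs \cite[Section 3.2]{KL24}. Equivalently, one chooses a handle decomposition of $C$ and attaches for each handle a Weinstein handle of the same index which contains it as a Lagrangian. These are the \emph{coupled handles} of \cite[Section 2]{EGL20}. The gluing can be done in an arbitrarily thin neighborhood of $\Lambda$. Up to deformation, it does not depend on the handle decomposition and is unchanged by Legendrian isotopy. For a compact manifold $N$ with boundary, $T^*N$ denotes the Weinstein domain built in this way from the empty set. It contains $N$ as a Lagrangian with Legendrian boundary.

\emph{Removing a disk.} Let $D\subset W$ be a Lagrangian disk with Legendrian boundary. After a standard deformation near $D$, the complement of a neighborhood of $D$ is a Liouville domain $W\setminus D$. One recovers $W$ from it by attaching a critical handle with cocore $D$; see \cite{EGL20,LS23}. By the parametric Lagrangian neighborhood theorem, the deformation class of $W\setminus D$ depends only on that of the pair $(W,D)$. The operation commutes with attaching handles away from $\partial D$. If $W$ is Weinstein and its Liouville vector field is tangent to $D$, then $W\setminus D$ is Weinstein \cite[Proposition 2.3]{EGL20}.

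\begin{thm}\label{thm:flexible}
The following hold in dimension $2n\geq6$:
\begin{enumerate}
\item\label{item:exist} \cite[Theorem 13.1]{CE12} Suppose that smooth handles of index less than $n$ are attached to a Weinstein domain, and that the almost complex structure extends over them. Then the resulting cobordism has a subcritical Weinstein structure extending the given one.
\item\label{item:unique} \cite[Theorem 14.5]{CE12} A flexible Weinstein domain diffeomorphic to $B^{2n}$ is deformation equivalent to the standard ball.
\item\label{item:isotropic} \cite[Chapter 7]{CE12} Formally isotopic isotropic embeddings of a closed manifold of dimension less than $n-1$ into a contact $(2n-1)$-manifold are isotopic through isotropic embeddings.
\item\label{item:loose} \cite[Proposition 2.9]{CM19} A Legendrian sphere that meets the belt sphere of an $(n-1)$-handle transversely in one point is loose.
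\end{enumerate}
\end{thm}

\subsection{Wrapped Fukaya categories}

We write $\cW(W)$ for the wrapped Fukaya category and $SH^*(W)$ for symplectic cohomology, both over $k$.

\begin{thm}\label{thm:floer}\mbox{}
\begin{enumerate}
\item\label{item:viterbo} \cite{Vit99,Rit13} An exact codimension zero embedding of Liouville domains $W\subset W'$ induces a unital ring map $SH^*(W')\to SH^*(W)$. If $SH^*(W)=0$, then $\cW(W)=0$.
\item\label{item:quotient} \cite{GPS24}, see also \cite[Section 1.2]{LS23}. If $W'$ is obtained from a Weinstein domain $W$ by attaching one critical handle with cocore $D$, then $\cW(W)$ is pretriangulated equivalent to the quotient $\cW(W')/D$.
\item\label{item:local} \cite[Section 2]{Abo12} Let $W$ carry a grading structure, let $M\subset W$ be a closed exact Lagrangian with vanishing Maslov class, and let $\cV$ be a local system of $k$-vector spaces on $M$, of any rank. Then $L\mapsto CF^*(L,(M,\cV))$ is an $A_\infty$-module over $\cW(W)$. For transverse $L$, this complex is $\bigoplus_{p\in L\cap M}\cV_p$.
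\item\label{item:sphere} \cite[Corollary 6.5]{Sei08} If the boundary of a Liouville domain $W$ is the standard contact sphere, then $SH^*(W)=0$.
\end{enumerate}
\end{thm}

\section{Weinstein domains associated with words}\label{sec:construction}

We first generalize the plumbing sector. Then we choose one sector of the new kind and glue it to a cotangent bundle that depends on a word.

\subsection{Linking data and linking sectors}\label{subsec:linking}

Let $N$ be a compact $n$-manifold with boundary. Set $\hat N=N\cup(\partial N\times[1,\infty))$, and let $r$ be the coordinate on the end. The completion of $T^*N$ is $T^*\hat N$ with the Liouville form
\[\lambda=p\,dq-d(p(v)),\]
where $v$ is a suitable gradient-like vector field equal to $\frac12r\partial_r$ on the end.

Let $U\subset\partial N$ be a compact submanifold of codimension zero. Choose $g\colon\partial N\to\R$ with regular value $0$ and $U=\{g\leq0\}$. Choose a Morse function $f$ on $\hat N$ that equals $r^2g$ on the end, and let $L$ be the graph of $df$. Then $\lambda|_L=d(f-v(f))$, and the primitive vanishes on the end. Moreover, $df$ has no zeros on the end. Hence $L$ is an exact Lagrangian whose Legendrian boundary $\Lambda$ is disjoint from $\partial N$.

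\begin{dfn}
We call $(N,U)$ \emph{linking data}. The \emph{linking sector} $\Pi(N,U)$ is the Weinstein domain $T^*N$ together with the Legendrians $\partial N$ and $\Lambda$. We identify $\Lambda$ with $\partial N$, and $L\cap T^*N$ with $N$, by projection.
\end{dfn}

\begin{rmk}\label{rmk:linking}\mbox{}
\begin{enumerate}
\item\label{item:pushoff} Scaling $f$ shows that $\Lambda$ is isotopic, in the complement of $\partial N$, to a small push-off of $\partial N$ with contact Hamiltonian $-g$. The functions $g$ that define a given $U$ form a convex set. So every small push-off with this pattern of signs represents $\Lambda$, and the linking sector depends, up to deformation, only on the diffeomorphism type of $(N,U)$.
\item\label{item:plumbing} Let $(N,U)=(D^2\times D^{n-2},\partial D^2\times D^{n-2})$. Then $T^*\hat N=\C^n$, and we can take for $f$ a nondegenerate quadratic form of index $2$. Its graph is isotopic to $i\R^n$ through Lagrangian planes transverse to $\R^n$. So $\Pi(N,U)$ is the plumbing sector of \cite[Section 3.3]{KL24}.
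\end{enumerate}
\end{rmk}

\subsection{A ball with two tunnels}\label{subsec:tunnels}

Let $\Sigma$ be the boundary connected sum of three copies of $S^1\times D^{n-2}$, with $\pi_1(\Sigma)$ free on $y,x_1,x_2$. Attach two $2$-handles that cancel $x_1$ and $x_2$. We obtain
\[\Sigma\subset\Sigma'\cong S^1\times D^{n-2}.\]
Attach an oriented $1$-handle to $\Sigma'\times[-1,1]$ along $\intr\Sigma\times\{1\}$, and call the new generator $z$. The new top level is $\Sigma'\#(S^1\times S^{n-2})$. It contains a framed link with two components: a circle representing $z$ that cancels the $1$-handle, and the core $y$ of $\Sigma'$ with the product framing.

The cocores of the two $2$-handles of $\Sigma'$ have codimension two in this level, and their meridians are $x_1$ and $x_2$. The complement of the cocores has free fundamental group on $x_1,x_2,y,z$. A finger move of a link component across the $i^{\text{th}}$ cocore multiplies its word by a conjugate of $x_i^{\pm1}$. Every conjugate can be realized, because the level has dimension at least three. The words
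\begin{equation}\label{eq:words}
r_1=z\cdot x_1z^{-1}x_1^{-1}\cdot x_1^2zx_1^{-2},\qquad r_2=y\cdot z\cdot x_2z^{-1}x_2^{-1}
\end{equation}
reduce to $z$ and $y$ when $x_1=x_2=1$. We can therefore isotope the framed link in $\Sigma'\#(S^1\times S^{n-2})$ to a link in $\Sigma\#(S^1\times S^{n-2})$ that represents $r_1$ and $r_2$. We fix such a link.

\begin{dfn}\label{dfn:N}
The linking data $(N,U)$ are given as follows, with corners rounded:
\begin{enumerate}[label=(\roman*)]
\item \emph{Base:} $\Sigma\times[-1,1]$.
\item \emph{Upper handles:} the $1$-handle $z$ and two $2$-handles along $r_1,r_2$.
\item \emph{Negative boundary:} $U=(\Sigma\times\{-1\})\cup(\partial\Sigma\times[-1,0])$.
\end{enumerate}
The linking data $(N',U')$ are defined in the same way, with $\Sigma'$ in place of $\Sigma$.
\end{dfn}

The manifold $N'$ is obtained from $N$ by attaching two $2$-handles along loops representing $x_1$ and $x_2$. We call them the \emph{tunnel handles}, and we write $T_1,T_2\cong S^1\times D^{n-2}$ for their attaching regions in $\partial N$.

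\begin{lem}\label{lem:N}\mbox{}
\begin{enumerate}
\item\label{item:ball} $(N',U')$ is diffeomorphic to $(D^2\times D^{n-2},\partial D^2\times D^{n-2})$.
\item\label{item:fox} Let $x_1,x_2$ be automorphisms of a vector space $V$. Letting $y$ and $z$ act trivially defines a local system on $N$. Its homology $H_*(N,U;V)$ is computed by the two-term complex \eqref{eq:map}.
\end{enumerate}
\end{lem}

\begin{proof}
In $N'$ we can undo the isotopy of the link. The first upper $2$-handle then cancels $z$, and the second is attached along the core of $\Sigma'\times\{1\}$ with the product framing. This proves (1).

For (2), we have $\pi_1(N)=\langle x_1,x_2,y,z\mid r_1,r_2\rangle$, and both relators become trivial when $y=z=1$. The pair $(N,U)$ has one $1$-cell and two $2$-cells. The boundary map is given by the Fox derivatives of \eqref{eq:words} with respect to $z$. At $y=z=1$, they are $1-x_1+x_1^2$ and $1-x_2$.
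\end{proof}

\subsection{Construction of the domains}

\subsubsection{The closed manifold}
Embed the presentation complex of $G$ in $\R^{n+1}$, and let $Q$ be a smooth regular neighborhood. Since the complex has codimension at least three, $\pi_1(\partial Q)=\pi_1(Q)=G$. Both $Q$ and the ball $N'\times[0,1]$ are parallelized as subsets of $\R^{n+1}$.

For a word $w$, choose an embedding $\nu_w\colon S^1\times D^{n-1}\to\partial Q$ whose core represents $w$. Glue two copies of $Q$ to $N\times[0,1]$ by identifying $T_i\times[0,1]\cong S^1\times D^{n-1}$ with the image of $\nu_w$, compatibly with orientations. The core has two normal framings, and they differ by the generator of $\pi_1(SO(n+1))$. We use the one for which the parallelizations match. Call the resulting parallelized manifold $Q_w$.

Set $M_w=\partial Q_w$. We regard $N$ as a submanifold of $M_w$ by removing a collar from $N\times\{0\}$, and we set $C_w=M_w\setminus\intr N$. Then
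\begin{equation}\label{eq:Cw}
C_w=C_0\cup(\partial Q\setminus\intr\operatorname{im}\nu_w)\cup(\partial Q\setminus\intr\operatorname{im}\nu_w).
\end{equation}
Here $C_0$ does not depend on $w$. It is a copy of $N$ with neighborhoods of two circles removed, so $\pi_1(C_0)=\pi_1(N)$.

\begin{lem}\label{lem:M}\mbox{}
\begin{enumerate}
\item\label{item:H1} $C_w$ is connected, and $H_1(C_w;\Z)=0$.
\item\label{item:extend} If $w=1$, the inclusion $N\subset M_w$ extends to an embedding of $N'$.
\item\label{item:system} If $w\neq1$, there is a nonzero local system $\cV$ on $M_w$ with $H_*(N,U;\cV)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $N'$ is a ball, $x_1$ and $x_2$ normally generate $\pi_1(N)$. By \eqref{eq:Cw}, the images of two copies of the perfect group $G$ normally generate $\pi_1(C_w)$. This proves (1).

Suppose that $w=1$. Homotopic circles in a manifold of dimension $n\geq4$ are isotopic, so the core of $\nu_w$ is an unknot in a ball. Gluing $Q$ along $\nu_w$ therefore amounts to attaching a $2$-handle along $T_i\times[0,1]$ and taking a boundary connected sum with $Q$. The parallelization extends over this handle, which determines its framing. Hence the handle is the product of the tunnel handle with $[0,1]$, and $Q_w=(N'\times[0,1])\natural Q\natural Q$. The sums can be taken away from $N'\times\{0\}$. This proves (2).

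Suppose that $w\neq1$, and take $V$ from Lemma \ref{lem:module}. Its two actions define local systems on the two copies of $Q$. Over $T_i\times[0,1]$, these are isomorphic to the local system of Lemma \ref{lem:N}\eqref{item:fox}. The three systems glue to one on $Q_w$, and its restriction to $M_w$ proves (3).
\end{proof}

\subsubsection{The Weinstein domain}

\begin{dfn}\label{dfn:X}
Let $X_w^+$ be the Weinstein domain obtained from $\Pi(N,U)$ by attaching
\begin{itemize}
\item the two tunnel handles, as coupled handles, along $\partial N$, and
\item the cotangent bundle $T^*C_w$ along $\Lambda$.
\end{itemize}
It contains the closed exact Lagrangian $M_w=L\cup C_w$ and the Lagrangian disk $D=N'$. We set
\[X_w=X_w^+\setminus D.\]
\end{dfn}

The Liouville vector field is tangent to $D$, so $X_w$ is Weinstein.

\subsection{Enlarging to a ball}

\begin{lem}\label{lem:topology}
The complex vector bundle $TX_w$ is trivial. With integer coefficients, $H_n(X_w)=H_{n-1}(X_w)=0$ and $H_{n-2}(X_w)$ is free.
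\end{lem}

\begin{proof}
The domain $X_w^+$ is homotopy equivalent to $M_w\cup_ND$. Its tangent bundle is the complexification of the real bundle obtained by gluing $TM_w$ and $TD$ along $TN$. This real bundle is stably trivial, by the choice of the parallelization of $Q_w$. A stably trivial complex bundle of rank $n$ over an $n$-complex is trivial. This proves the first claim. It also gives a grading structure on $X_w^+$ for which $M_w$ has vanishing Maslov class.

Since $D$ is contractible, for $j>0$ we have
\[H_j(X_w^+)\cong H_j(M_w,N)\cong H^{n-j}(C_w).\]
By Lemma \ref{lem:M}\eqref{item:H1}, this group is $\Z[M_w]$ for $j=n$, zero for $j=n-1$, and free for $j=n-2$. The points of $M_w\cap D$ are the critical points of $f$, so $M_w\cdot D=\pm\chi(N,U)=\pm1$. Thus $H_n(X_w^+)\to H_n(X_w^+,X_w)=\Z$ is an isomorphism. The other relative groups vanish, and the exact sequence of the pair gives the result.
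\end{proof}

\begin{dfn}
An \emph{enlargement} of $X_w$ is a Liouville domain, diffeomorphic to $B^{2n}$, that is obtained by attaching a subcritical Weinstein cobordism to a domain deformation equivalent to $X_w$.
\end{dfn}

\begin{prp}\label{prp:enlarge}
Every $X_w$ has an enlargement.
\end{prp}

\begin{proof}
Fix a complex trivialization of $TX_w$. In a $2n$-manifold with handles of index at most $n$, every class in $\pi_i$ with $i\leq n-2$ is represented by an embedded sphere in the boundary. If the manifold is parallelized, this sphere has trivial normal bundle. Since $\pi_i(SO(2n-i-1))\to\pi_i(SO(2n))$ is onto, it has a framing for which the trivialization extends over the attached $(i+1)$-handle.

Using such handles of index at most $n-2$, make the manifold $(n-3)$-connected. These handles do not change $H_{n-1}$ or $H_n$, and they keep $H_{n-2}$ free. By Lemma \ref{lem:topology} and the Hurewicz theorem, attaching $(n-1)$-handles along a basis of $H_{n-2}$ now gives a contractible manifold. Its boundary is simply connected, so it is a ball by the $h$-cobordism theorem. The trivialization extends the almost complex structure, and Theorem \ref{thm:flexible}\eqref{item:exist} applies.
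\end{proof}

Our strategy for the next two sections is to show that the conclusions of Theorem \ref{thm:intro} hold for \emph{every} enlargement. An algorithm will then only have to search for one.

\section{The wrapped Fukaya category for a nontrivial word}\label{sec:nontrivial}

\subsection{The statement}

\begin{thm}\label{thm:nontrivial}
If $w\neq1$ in $G$, then $\cW(X_w)\neq0$, and every enlargement $Y$ of $X_w$ satisfies $SH^*(Y)\neq0$.
\end{thm}

We prove it after computing the contribution of the linking sector.

\subsection{Floer cohomology in the linking sector}

\begin{lem}\label{lem:morse}
Let $\cV$ be a local system on $M_w$. Up to regrading, $HF^*(D,(M_w,\cV))$ is isomorphic to $H_*(N,U;\cV)$ or to $H^*(N,U;\cV)$. Which of the two occurs depends only on sign conventions.
\end{lem}

\begin{proof}
Write $\Pi=\Pi(N,U)$. The Lagrangians $D$ and $M_w$ intersect only in $\Pi$. They are conical near $\partial\Pi$, and their primitives vanish there. Choose an almost complex structure of contact type along $\partial\Pi$. By the integrated maximum principle \cite[Lemma 7.2]{AS10a}, all strips stay in $\Pi$. So our complex is the Floer complex of $N$ and $(L,\cV)$ computed in $\Pi$.

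We compare it with a complex in a closed cotangent bundle. Choose $R$ so that $\Pi$ lies over $\hat N\cap\{r<R\}$, and let $\tilde N$ be the double of $\hat N\cap\{r\leq R\}$. Extend $\cV|_N$ to $\tilde N$ by the folding map. Extend $f$ to a Morse function $\tilde f$ on $\tilde N$ that has no critical point of value $0$ outside $N$. Cutting off the function $p(v)$ makes $\Pi$ a Liouville subdomain of $T^*\tilde N$.

Take $\epsilon>0$ so small that the critical values of $\tilde f$ outside $N$, and those of $g$, lie outside $[-\epsilon,\epsilon]$. The backward Liouville flow moves $L$ by a compactly supported exact isotopy. It leaves $f$ unchanged on the end and shrinks its critical values. We may therefore assume that the critical values of $f$ lie in $(-\epsilon,\epsilon)$.

Consider the Floer complex of the zero section and the graph of $d\tilde f$ in the action window $(-\epsilon,\epsilon)$. Its generators are the points of $N\cap L$. The same maximum principle confines the strips between them to $\Pi$. Indeed, the integral of the Liouville form vanishes along each boundary arc outside $\Pi$, because the primitives vanish at its endpoints. Hence this window is again our complex.

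On the other hand, Floer's theorem \cite{Flo89} identifies strips with gradient lines of $\tilde f$, after rescaling the fibers and for a suitable almost complex structure. The boundary paths of a strip are homotopic to the gradient line, so the identification respects local coefficients. The cohomology of an action window does not depend on the almost complex structure. Thus our complex computes the Morse homology or cohomology of $\tilde f$ in the window $(-\epsilon,\epsilon)$. Since $g$ has no critical values there, we can use a gradient-like field that is tangent to $\partial N$ on $\{|\tilde f|\leq\epsilon\}$. The trajectories then stay in $N$, and we obtain the Morse complex of the pair $(N,\{g\leq0\})=(N,U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nontrivial}]
Take $\cV$ from Lemma \ref{lem:M}\eqref{item:system}. Then $H_*(N,U;\cV)=0$, and the dual local system satisfies $H^*(N,U;\cV^\vee)=0$. By Lemma \ref{lem:morse}, after replacing $\cV$ with $\cV^\vee$ if necessary, we have
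\[HF^*(D,(M_w,\cV))=0.\]
So the module of Theorem \ref{thm:floer}\eqref{item:local} is acyclic on every object split-generated by $D$.

Let $F$ be the cocore of a critical handle of $T^*C_w$. It meets $M_w$ transversely in one point, so $HF^*(F,(M_w,\cV))$ is a fiber of $\cV$ and is nonzero. Hence $D$ does not split-generate $F$, and $\cW(X_w^+)/D\neq0$. By Theorem \ref{thm:floer}\eqref{item:quotient}, $\cW(X_w)\neq0$. Theorem \ref{thm:floer}\eqref{item:viterbo} now gives $SH^*(X_w)\neq0$ and then $SH^*(Y)\neq0$.
\end{proof}

\section{The Weinstein structure for a trivial word}\label{sec:trivial}

\subsection{The statements}

\begin{thm}\label{thm:trivial}
If $w=1$ in $G$, every enlargement of $X_w$ is deformation equivalent to the standard ball.
\end{thm}

The main step is the following proposition.

\begin{prp}\label{prp:three}
If $w=1$ in $G$, one can attach two Weinstein $3$-handles to $X_w$, along disjoint spheres, so that the result is deformation equivalent to a subcritical domain.
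\end{prp}

When $w=1$, each tunnel is filled twice in $X_w^+$, once by a handle of $D$ and once by a handle of $M_w$. The $3$-handles make the two fillings parallel, which turns $\Pi(N,U)$ into the plumbing sector $\Pi(N',U')$.

\subsection{Proofs}

We begin in dimension two. Give $\C$ the coordinates $t+i\tau$ and the Liouville form $\lambda_0=\frac12(\tau\,dt-t\,d\tau)$. Call a properly embedded line $I$ in the open upper half-plane \emph{admissible} if its ends lie on two rays from the origin and $\int_I\lambda_0=0$.

\begin{lem}\label{lem:plane}
For every admissible $I$, there is a compactly supported function $F$ on $\C$, vanishing near $\R$, with the following properties. The form $\lambda_0+dF$ is Weinstein and vanishes on $\R$ and on $I$. Its critical points are a minimum on $\R$, a minimum on $I$, and a saddle lying on neither.
\end{lem}

\begin{proof}
Join two standard disks by a Weinstein $1$-handle, away from a diameter of each, and complete. This surface has the required critical points, and its Liouville form vanishes on the two completed diameters. Cancel the saddle against the second minimum by a homotopy supported in a disk around the trajectory joining them. By Moser's argument we can keep the area form fixed, so the Liouville form changes by the differential of a function supported in that disk. The new Liouville flow identifies the surface with $(\C,\lambda_0)$, the first diameter with $\R$, and the second with an admissible line. This proves the lemma for one admissible line.

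Any two admissible lines are isotopic through admissible lines: take a smooth isotopy with radial ends, and correct the integral of $\lambda_0$ by a bump far out on one end. Since the integral is constant, the isotopy is induced by a Hamiltonian isotopy that is the identity near $\R$ and preserves $\lambda_0$ outside a compact set. Such a map changes $\lambda_0$ by the differential of a compactly supported function vanishing near $\R$. Transporting the first example proves the lemma.
\end{proof}

\begin{lem}\label{lem:tunnels}
Up to deformation, the linking sector $\Pi(N',U')$, together with its zero section $N'$, is obtained from $\Pi(N,U)$ by attaching
\begin{enumerate}[label=(\roman*)]
\item the two tunnel handles, as coupled handles, along $\partial N$,
\item the two tunnel handles, as coupled handles, along $\Lambda$, and then
\item two $3$-handles, along disjoint spheres that miss both resulting Legendrians.
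\end{enumerate}
The zero section $N'$ is the union of $N$ and the Lagrangian handles in (i).
\end{lem}

\begin{proof}
\emph{A model for $\Lambda$.} Let $A=T^*\Sigma$, with contact form $\alpha$ and Reeb flow $\rho^s$ on $\partial A$. By Definition \ref{dfn:N}, the domain $T^*N$ is $A\times D^2$, with corners rounded, together with three upper handles. These are attached in $A\times\partial D^2$, near $\intr\Sigma\times\{1\}$.

Choose an odd function $h\colon\R\to\R$ with $h'>0$ and $h(t)=t^2$ for $t\geq\frac12$. Set $\kappa=h-\frac12th'$, which has compact support. The line $I_\delta=\{\tau=\delta h'(t)\}$ satisfies $\lambda_0|_{I_\delta}=\delta\,d\kappa$, so it is admissible for $\delta>0$. Define
\[\Lambda_\delta=\big\{(\rho^{-\delta\kappa(t)}(u),\zeta)\mid u\in\partial\Sigma,\ \zeta=t+i\tau\in I_\delta\cap D^2\big\}\ \cup\ \big(\Sigma\times(I_\delta\cap\partial D^2)\big).\]
This is a Legendrian in $\partial(A\times D^2)$. Near the corners it is the boundary of the conical Lagrangian $\Sigma\times I_\delta$, so the rounding causes no difficulty.

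At $\delta=0$, it is the boundary of the zero section. The contact Hamiltonian of the family at $\delta=0$ is $-\kappa-\frac12th'=-h(t)$, and $\{h\leq0\}$ is exactly $U$. Extend the family over the upper handles with a negative Hamiltonian, changing it only near their attaching regions. By Remark \ref{rmk:linking}\eqref{item:pushoff}, we obtain a model of $\Lambda$ for small $\delta>0$. The same formulas, with $A'=T^*\Sigma'$ in place of $A$, give a model of the Legendrian $\Lambda'$ of $\Pi(N',U')$.

\emph{Changing the Liouville form.} Take $F$ from Lemma \ref{lem:plane} for $I=I_\delta$. Then $F=-\delta\kappa$ on $I_\delta$. Replacing $h(t)$ and $F(\zeta)$ with $c^2h(t/c)$ and $c^2F(\zeta/c)$ for small $c$, we may assume that $F$ is supported in $\{|\zeta|<\frac12\}$. This moves $\Lambda$ and $\Lambda'$ by Legendrian isotopies that miss the zero sections.

Add $s\,dF$ to the Liouville form on $A\times D^2$, for $0\leq s\leq1$. This is a Liouville homotopy of $T^*N$. It is constant near $N$ and on the upper handles. On $\partial A\times D^2$, the map
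\[\psi_s(u,\zeta)=(\rho^{sF(\zeta)}(u),\zeta)\quad\text{satisfies}\quad\psi_s^*(\alpha+\lambda_0)=\alpha+\lambda_0+s\,dF.\]
Extend $\psi_s$ by the identity, and carry $\Lambda$ along as $\psi_s^{-1}(\Lambda)$. At $s=1$, away from the upper handles, it becomes the boundary of $\Sigma\times I_\delta$. Make the same change on $T^*N'$.

\emph{Reading off the handles.} Now $A'\times D^2$ has a product Weinstein structure whose Liouville vector field is tangent to the disjoint Lagrangians $\Sigma'\times\R$ and $\Sigma'\times I_\delta$. The domain $A'$ is obtained from $A$ by two coupled $2$-handles. Each of them gives three critical points of the product, one for each critical point of $\lambda_0+dF$.

The minimum on $\R$ gives a $2$-handle coupled to $\Sigma'\times\R$, and the minimum on $I_\delta$ gives a $2$-handle coupled to $\Sigma'\times I_\delta$. Each of these Lagrangian handles is a $2$-handle of $\Sigma'$ times an interval, so it is a tunnel handle with its given framing. The saddle gives a $3$-handle. Its critical point lies on neither Lagrangian, and both Lagrangians are closed subsets invariant under the flow. So its attaching sphere misses both Legendrians.

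The stable manifolds of these critical points meet $\partial(A\times D^2)$ inside $\partial A\times D^2$, away from the upper handles, and those belonging to different tunnels are disjoint. Hence the six handles can be attached after the upper handles, in the order stated.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:three}]
By Lemma \ref{lem:M}\eqref{item:extend}, the cobordism $C_w$ consists of the two tunnel handles followed by $C'=M_w\setminus\intr N'$. Thus $X_w^+$ is obtained from $\Pi(N,U)$ by attaching the handles (i) and (ii) of Lemma \ref{lem:tunnels}, and then $T^*C'$. The handles (iii) miss both Legendrians, so they can be attached last. We get
\[X_w^+\cup(\text{two $3$-handles})\simeq\Pi(N',U')\cup_{\Lambda'}T^*C',\]
and $D$ corresponds to the zero section $N'$.

By Lemma \ref{lem:N}\eqref{item:ball} and Remark \ref{rmk:linking}\eqref{item:plumbing}, $\Pi(N',U')$ is the plumbing sector. So the right-hand side is the cotangent bundle of a closed manifold $D^n\cup C'$, and $D$ is the cotangent fiber at the center of $D^n$. This fiber is the cocore of the top handle for a handle decomposition in which $D^n$ comes last. Removing it leaves $T^*C'$. Therefore
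\[X_w\cup(\text{two $3$-handles})\simeq T^*C'.\]
Since $C'$ is connected and has nonempty boundary, it has a handle decomposition without $n$-handles. Hence $T^*C'$ is subcritical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trivial}]
Let $Y$ be an enlargement, and let $\sigma_1,\sigma_2\subset\partial X_w$ be the attaching spheres from Proposition \ref{prp:three}. The stable manifolds of the cobordism from $X_w$ to $Y$ meet $\partial X_w$ in dimension at most $n-2$. After a small isotropic perturbation, the $2$-spheres $\sigma_i$ miss them. The Liouville flow then carries the $\sigma_i$ to $\partial Y$, and the $3$-handles can be attached before or after the cobordism. By Proposition \ref{prp:three},
\[Y':=Y\cup(\text{two $3$-handles})\]
is deformation equivalent to a subcritical domain.

Next we cancel the $3$-handles in $Y'$. The manifold $\partial Y$ is a sphere of dimension $2n-1\geq7$, so the link $\sigma_1\sqcup\sigma_2$ is smoothly trivial. The remaining formal data of a framed isotropic $2$-sphere lie in $\pi_2(U(n-1))$ and in $\pi_3$ of the Stiefel manifold of $2$-frames in $\R^{2n-1}$. The first group is zero, and so is the second, because that manifold is $(2n-4)$-connected. By Theorem \ref{thm:flexible}\eqref{item:isotropic}, the framed spheres $\sigma_i$ are isotopic to standard ones in disjoint Darboux balls. These are the attaching spheres of the $3$-handles in cancelling pairs of index $3$ and $4$.

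Attach the two cancelling $4$-handles to $Y'$, one at a time. The result is deformation equivalent to $Y$. For $n\geq5$ these handles are subcritical. For $n=4$ they are attached along loose Legendrians, by Theorem \ref{thm:flexible}\eqref{item:loose}. In both cases $Y$ is deformation equivalent to a flexible domain. It is diffeomorphic to a ball, so Theorem \ref{thm:flexible}\eqref{item:unique} completes the proof.
\end{proof}

\section{Recognition problems}\label{sec:recognition}

\subsection{Computing an enlargement}

In this subsection, semialgebraic sets and maps are defined over the real algebraic numbers and have class $C^m$, for a fixed large $m$. Such objects can be enumerated, and first-order statements about them are decidable by the Tarski--Seidenberg theorem. Smooth data on compact manifolds can be approximated by them, relative to a region where the data are already semialgebraic. See \cite{BCR98,Shi87}.

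\begin{prp}\label{prp:effective}
There is an algorithm that assigns to a word $w$ a polynomial Liouville form $\lambda_w$ such that $(B^{2n},\lambda_w)$ is an enlargement of $X_w$.
\end{prp}

\begin{proof}
We first compute a model of $X_w$. By \eqref{eq:Cw}, the domain $X_w$ is the union of a piece $P$ that does not depend on $w$ and two copies of the disk cotangent bundle of $\partial Q\setminus\intr\operatorname{im}\nu_w$ with the canonical Liouville form. They are glued over collars by the cotangent lift of $\nu_w$.

Fix once and for all semialgebraic models of $\partial Q$, of its stable framing, of loops representing the generators of $G$, and of $P$. We choose the Liouville form on $P$ to be canonical over the collars. This is possible because the Liouville condition is open. Given $w$, enumerate semialgebraic embeddings $S^1\times D^{n-1}\to\partial Q$, together with semialgebraic homotopies certifying that the core represents $w$ and has the required framing. By approximation, this search ends. A partition of unity gives a metric that agrees with the fixed one on the collars. We have then computed a semialgebraic model $(X_w,\theta_w)$.

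Now enumerate triples $(\lambda,j,\phi)$, where $\lambda$ is a $1$-form with rational polynomial coefficients, $j\colon X_w\to\intr B^{2n}$ is a semialgebraic map, and $\phi$ is a polynomial with real algebraic coefficients. Test the following conditions:
\begin{enumerate}[label=(\roman*)]
\item $\lambda$ is a Liouville form on $B^{2n}$, with Liouville vector field $Z$.
\item $j$ is an embedding, and $(1-s)\theta_w+s\,j^*\lambda$ is a Liouville form on the domain $X_w$ for every $s\in[0,1]$.
\item On $B^{2n}\setminus j(\intr X_w)$, the function $\phi$ is Morse with all indices less than $n$, and $d\phi(Z)\geq c\,(|Z|^2+|d\phi|^2)$ for some $c>0$.
\end{enumerate}
Each condition is first-order, so it is decidable. If all three hold, then $(B^{2n},\lambda)$ is an enlargement. Indeed, $Z$ is transverse to the boundary of the cobordism in (iii), so the Lyapunov function can be changed to one that is constant on each end.

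It remains to see that some triple passes the test. Identify an enlargement from Proposition \ref{prp:enlarge} with $B^{2n}$, and approximate its Liouville form and the inclusion of $X_w$. Conditions (i) and (ii) are open. The zeros of $Z$ in the cobordism are nondegenerate, so they move slightly, to points with algebraic coordinates. Approximate the Lyapunov function in the $C^2$ topology by a polynomial that is critical at these points. The inequality in (iii) persists near the zeros because it holds for the linearizations, and it persists elsewhere by compactness.
\end{proof}

\subsection{The main theorem and its consequences}

\begin{thm}\label{thm:main}
Fix $n\geq4$. Let $G$ be as in Lemma \ref{lem:group}, and let $\lambda_w$ be computed as in Proposition \ref{prp:effective}. Then $(B^{2n},\lambda_w)$ is deformation equivalent to a Weinstein domain. It is deformation equivalent to the standard ball if $w=1$, and it satisfies $SH^*(B^{2n},\lambda_w)\neq0$ if $w\neq1$.
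\end{thm}

\begin{proof}
The first claim holds for every enlargement, because $X_w$ is Weinstein. The other two are Theorems \ref{thm:trivial} and \ref{thm:nontrivial}.
\end{proof}

\begin{cor}\label{cor:undecidable}
Fix $n\geq4$. For each of the following properties, no algorithm decides whether a polynomial Liouville form $\lambda$ on $B^{2n}$ has it, even if $\lambda$ is promised to be Weinstein up to deformation:
\begin{enumerate}
\item The completion is symplectomorphic to the standard $\R^{2n}$.
\item The boundary is contactomorphic to the standard $S^{2n-1}$.
\item The domain is deformation equivalent to a subcritical Weinstein domain.
\item The domain is deformation equivalent to a flexible Weinstein domain.
\item The domain embeds symplectically in the standard $\R^{2n}$.
\item The symplectic cohomology over $\mathbb{F}_2$ vanishes.
\end{enumerate}
\end{cor}

\begin{proof}
A domain deformation equivalent to the standard ball has all six properties. Conversely, each property implies (6). Indeed, (3) implies (4), which implies (1) by Theorem \ref{thm:flexible}\eqref{item:unique}, and (1) implies (5). A symplectic embedding of a ball is exact, so (5) implies (6) by Theorem \ref{thm:floer}\eqref{item:viterbo} and the vanishing of symplectic cohomology for a large standard ball. Finally, (2) implies (6) by Theorem \ref{thm:floer}\eqref{item:sphere}.

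By Theorem \ref{thm:main}, $\lambda_w$ has any one of these properties if and only if $w=1$. An algorithm for that property would solve the word problem of $G$.
\end{proof}

\begin{rmk}
The corollary fails for $n=2$, where every Liouville structure on the ball has standard boundary and standard completion \cite{Gro85,Eli92}. We do not settle the case $n=3$. Our argument needs $G$ to be the fundamental group of a closed $n$-manifold, and it needs $3$-handles to be subcritical. Both requirements fail for $n=3$.
\end{rmk}

\end{document}
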